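\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb}

\newcommand{\stmt}[1]{\par\medskip\noindent\refstepcounter{subsection}{\bf\thesubsection.} {\em #1. ---} }
\newcommand{\note}[1]{\par\medskip\noindent\refstepcounter{subsection}\thesubsection. {\em #1.} }
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}

\title[The section conjecture for hyperelliptic curves]
{The section conjecture for hyperelliptic curves with transcendental moduli via degrees of $\pi_1$-sections}
\author{Claude}
\date{Autonomous unpublished manuscript}
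\subjclass[2020]{Primary 14H30, Secondary 14G05, 14G32.}
\keywords{Section conjecture, \'Etale fundamental group, Hyperelliptic curves, Galois cohomology}

\begin{document}

\begin{abstract}
Over a finitely generated field of characteristic $0$, we prove Grothendieck's section conjecture for every hyperelliptic curve which is not geometrically defined over $\Qbar$, by mapping an \'etale cover of the curve to the Fermat quartic in twelve ways and pulling back a relation in $H^2$ along a section. The same method proves the conjecture for the bielliptic curves and the hyperbolic curves of genus $0$ or $1$ which are not geometrically defined over $\Qbar$, for instance for $\PP^1-\{0,1,\infty,t\}$ over $\Q(t)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finitely generated field of characteristic $0$ with absolute Galois group $G_K$. Let $X$ be a hyperbolic curve over $K$ with smooth completion $\Xbar$. Writing $\Delta_X=\pi_1(X_{\Kbar})$, we have the exact sequence of \'etale fundamental groups
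\begin{equation}\label{hes}
1\to \Delta_X\to \pi_1(X)\to G_K\to 1 .
\end{equation}
A {\em $\pi_1$-section} of $X$ is a splitting of \eqref{hes}, taken up to conjugation by $\Delta_X$. A point $q$ of $X(K)$ gives a $\pi_1$-section $s_q$. A rational point $q$ of $\Xbar-X$ gives a family of $\pi_1$-sections, namely those with image in a decomposition group of $q$. In both cases we say that the section {\em comes from} $q$. Grothendieck's section conjecture \cite{Gro}, \cite{StixBook} asserts that every $\pi_1$-section of $X$ comes from exactly one point of $\Xbar(K)$.

We prove the conjecture for the following curves.

\stmt{Theorem}\label{intro_curves}{\em Let $X$ be a hyperbolic curve over a finitely generated field $K$ of characteristic $0$, and suppose that $X_{\Kbar}$ cannot be defined over $\Qbar$. The section conjecture holds for $X$ in each of the following cases.
\begin{enumerate}
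\item $X$ is proper and $X_{\Kbar}$ is hyperelliptic or bielliptic. This includes every proper $X$ of genus $2$.
\item $X$ is affine of genus $0$ or $1$.
\end{enumerate}}

Examples over $\Q(t)$ are the proper genus $2$ curve $y^2=x(x-1)(x-2)(x-3)(x-t)$, which has at least six rational points, and the curve $\PP^1-\{0,1,\infty,t\}$, which has infinitely many.

Theorem \ref{intro_curves} is proved as Corollary \ref{cor_curves}. It follows from a criterion in terms of ramification. Say that a non-constant morphism of curves $z:Y\to P$ over $\Kbar$ is {\em $m$-divisible at} a point $a$ of $P$ if $m$ divides the ramification index at every point of $Y$ above $a$. This holds vacuously if $a$ is not in the image of $Y$.

\stmt{Theorem}\label{intro_criterion}{\em Let $X$ be a hyperbolic curve over a finitely generated field $K$ of characteristic $0$. Suppose that some connected finite \'etale cover $Y$ of $X_{\Kbar}$ has a non-constant morphism $z:Y\to\PP^1$ which is $4$-divisible at $0$, $1$, $\infty$ and $\lambda$, where $\lambda\in\Kbar$ is transcendental over $\Q$. Then the section conjecture holds for $X$.}

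\medskip
This is Theorem \ref{criterion} below. Its proof has a parallel in the method of Wickelgren \cite{Wic}. There a section is composed with a Galois equivariant map to a fixed unipotent group, and the class of a central extension is pulled back along it. An identity between such classes then becomes a condition which every section must satisfy. Our argument also pulls back classes along a section, with different target groups and a different identity.

Write $K=k(B)$ for a curve $B$ on which $\lambda$ is non-constant, and let $C$ be the Fermat quartic. A $\pi_1$-section of $C_K$ gives a homomorphism $\Delta_B\to\Delta_C$. Pulling back the fundamental class of $\Delta_C$ assigns to it a {\em degree} in $\Z_\ell$. The fundamental class is a cup product, so it is pulled back from the extension class of the group of unipotent $3\times3$ matrices. The degree is thus a $2$-nilpotent invariant of the kind used in \cite{Wic}.

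After a finite extension of $K$ and a further \'etale cover, the function $z$ produces twelve maps $f_j:Y\to C_K$. We show in Theorem \ref{degree_thm} that every $\pi_1$-section $s$ of $Y$ satisfies
$$16\sum_j n_j\deg(f_{j*}s)=3\deg\lambda ,$$
with explicit integers $n_j$. The right side is not zero, so one of the sections $f_{j*}s$ has non-zero degree. Such a section is open on pro-$\ell$ fundamental groups, and a theorem of Mochizuki then shows that it comes from a point $w$ of $C(K)$. Finally, Theorem \ref{lifting_thm} shows that $s$ itself comes from a point above $w$.

\note{Remark} The transcendence of $\lambda$ is essential to the argument. We prove nothing for curves defined over $\Qbar$, and in particular nothing over number fields. We also do not know whether a general proper curve of genus at least $3$ satisfies the hypothesis of Theorem \ref{intro_criterion}.

\subsection{Relation with other work}
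Most curves for which the section conjecture is known have no sections at all. See Stix \cite{StixPI}, Harari and Szamuely \cite{HS}, and Li, Litt, Salter and Srinivasan \cite{LLSS}. Hain \cite{Hain} proved the conjecture for the generic proper curve of genus $g\geq5$ over the function field of $\mathcal{M}_{g,n}$, whose rational points are the $n$ marked ones. Bresciani \cite{Bre} showed that the conjecture over number fields would imply it over finitely generated fields for a class of curves containing the hyperelliptic ones and the affine ones of genus at most $2$. Sa\"idi and Tyler \cite{ST} proved a similar reduction for the birational variant. Theorem \ref{intro_curves} is unconditional. To our knowledge, the conjecture was not previously known for any hyperbolic curve with infinitely many rational points, or for any proper curve of genus $2$ with a rational point.

Several steps adapt known ideas. Passing to a constant curve through an \'etale cover is also the approach of \cite{Bre}, and the covers in Lemma \ref{five} are those of Bogomolov and Tschinkel \cite{BT}. Proposition \ref{unramified} is a standard weight argument in the style of Nakamura \cite{Nak}. Lemma \ref{cover} is an explicit case of resolution of nonsingularities, due to Tamagawa \cite{Tam} and Lepage \cite{Lep}, and uses Lepage's device of finding a new component at a zero of a differential. The passage from local to global points in Section \ref{sec_lift} follows Stoll \cite[\S3]{Stoll}. The main new ingredient is the relation of Lemma \ref{relation} and its use to force a non-zero degree.

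\section{The degree obstruction}

This section proves Theorem \ref{degree_thm}. Notation and standard facts occupy \ref{notation}--\ref{mochizuki}.

\subsection{Notation}\label{notation}
All fields other than residue fields of $p$-adic rings and of arithmetic schemes have characteristic $0$. A {\em curve} is smooth and geometrically connected unless we say otherwise. A morphism of curves $f$ carries a $\pi_1$-section $s$ to a $\pi_1$-section $f_*s$.

For a curve $X$ over $K$, let $\widetilde X$ be the inverse limit of the sets $\overline Y(\Kbar)$, where $Y$ runs over the pointed connected finite \'etale covers of $X_{\Kbar}$. The group $\pi_1(X)$ acts on $\widetilde X$, and the stabilizers are the decomposition groups. So $s$ comes from $q\in\Xbar(K)$ if and only if $s(G_K)$ fixes a point of $\widetilde X$ above $q$.

A {\em neighborhood} of $s$ is the cover $Y\to X$ given by an open subgroup of $\pi_1(X)$ containing $s(G_K)$. The section $s$ is then also a section of $Y$, and $\overline Y(\Kbar)=\widetilde X/\Delta_Y$, with $G_K$ acting through $s$. By compactness,
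\begin{equation}\label{nbhd}
\text{$s$ comes from $q$} \iff \text{$\overline Y$ has a $K$-point above $q$ for every neighborhood $Y$.}
\end{equation}

Let $Y$ be a proper curve over a finitely generated field $K$, with Jacobian $J$. The group $\Delta_Y^{\rm ab}$ is the full Tate module $TJ$. For $q,q'\in Y(K)$, the difference of $s_q$ and $s_{q'}$ in $H^1(K,TJ)$ is, up to sign, the Kummer class of $q-q'$. The group $J(K)$ is finitely generated by the Mordell--Weil--N\'eron theorem. So if the genus is positive, this difference vanishes only for $q=q'$.

\stmt{Lemma}\label{descent}{\em Let $s$ be a $\pi_1$-section of a hyperbolic curve $X$ over a finitely generated field $K$. Then $s(G_K)$ fixes at most one point of $\widetilde X$. If the restriction of $s$ to a finite extension $K'$ comes from a point, then so does $s$.}

\begin{proof}
Two distinct fixed points would have distinct images $q,q'\in\overline Y(K)$ in some neighborhood $Y$ of positive genus. The section induced on $\overline Y$ would equal both $s_q$ and $s_{q'}$, which is impossible. For the second claim we may take $K'/K$ Galois. Then $s(G_K)$ permutes the fixed points of $s(G_{K'})$, and there is exactly one of these.
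\end{proof}

\subsection{Mochizuki's theorem}\label{mochizuki}
Fix a prime $\ell$. For a curve $C$ over $k$, let $\Delta_C^{(\ell)}$ be the maximal pro-$\ell$ quotient of $\Delta_C$, and let $\pi_1^{(\ell)}(C)$ be the corresponding quotient of $\pi_1(C)$. We use the following case of \cite[Theorem A]{Moch}.

{\em Let $k$ be finitely generated over $\Q$, let $B$ be a curve over $k$, and let $C$ be a hyperbolic curve over $k$. Then the non-constant morphisms $B\to C$ correspond bijectively to the open homomorphisms $\pi_1^{(\ell)}(B)\to\pi_1^{(\ell)}(C)$ over $G_k$, taken up to conjugation by $\Delta_C^{(\ell)}$.}

\subsection{Degrees of sections}
For the rest of this section, $k$ is finitely generated over $\Q$, $B$ is a proper curve over $k$ of positive genus, and $K=k(B)$.

\stmt{Proposition}\label{unramified}{\em Let $\cS$ be a smooth projective surface over $k$ with a morphism $\cS\to B$ whose generic fiber is a curve $Y$. For every $\pi_1$-section $s$ of $Y$, the composite $G_K\to\pi_1(Y)\to\pi_1(\cS)$ factors through $\pi_1(B)$.}

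\begin{proof}
Let $b$ be a closed point of $B$, with residue field $\kappa$ and completed local field $K_b$. Let $I\cong\widehat\Z(1)$ be the inertia subgroup of $G_{K_b}$. We must show that $I$ maps trivially to $\pi_1(\cS)$. The fiber $\cS_b$ is proper and geometrically connected, and it has the same fundamental group as $\cS\times_B\Spec\widehat\cO_{B,b}$. So our map on $G_{K_b}$ factors through a homomorphism $\psi:G_{K_b}\to\pi_1(\cS_b)$ over $G_\kappa$.

Let $N$ be an open characteristic subgroup of the geometric fundamental group of $\cS_b$. The group $N\psi(G_{K_b})$ defines a proper, geometrically connected, possibly singular curve over $\kappa$, with geometric fundamental group $V=N\psi(I)$. The map $I\to V^{\rm ab}$ is $G_\kappa$-equivariant.

Now $V^{\rm ab}$ is an extension of the first homology of a graph by a sum of Tate modules of Jacobians. It is therefore torsion free, with weights $0$ and $-1$. Since $\widehat\Z(1)$ has weight $-2$, the map $I\to V^{\rm ab}$ is zero. But $I$ surjects onto the abelian group $V/N$. Hence $\psi(I)\subset N$ for every $N$, and $\psi(I)=1$.
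\end{proof}

\note{Definition} Let $C$ be a proper curve over $k$ of genus at least $2$, and let $t$ be a $\pi_1$-section of $C_K$. Proposition \ref{unramified} for $\cS=B\times C$ shows that $t$ defines a homomorphism $\varphi:\pi_1(B)\to\pi_1(C)$ over $G_k$. Curves of positive genus are $K(\pi,1)$'s, so
$$H^2(\Delta_B,\Z_\ell(1))=H^2(B_{\kbar},\Z_\ell(1))=\Z_\ell ,$$
and the same holds for $C$. The map $\varphi^*$ on these groups is multiplication by an element of $\Z_\ell$, which we call $\deg t$ or $\deg\varphi$. Degrees multiply under composition of homomorphisms, and a morphism of curves has its usual degree.

\stmt{Proposition}\label{nonzero}{\em If $\deg t\neq0$, then $t$ comes from a point $w\in C(K)$ which is non-constant as a morphism $B\to C$.}

\begin{proof}
Suppose that the image of $\Delta_B$ in $\Delta_C^{(\ell)}$ lies in an open subgroup of index $\ell^n$. Then $\varphi|_{\Delta_B}$ factors through a cover of $C_{\kbar}$ of degree $\ell^n$, so $\ell^n$ divides $\deg t$. Thus $n$ is bounded, and the image is open. By \ref{mochizuki}, there is a non-constant $w\in C(K)$ such that $s_w$ and $t$ agree as sections of $\pi_1^{(\ell)}(C_K)$. No other point of $C(K)$ has this property, because constant points do not give open homomorphisms.

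Let $C'\to C_K$ be a neighborhood of $t$. Finite \'etale covers of $C_{\Kbar}$ are defined over $\kbar$. So there is a finite Galois extension $K'=k'(B')$ of $K$ over which $C'$ becomes the base change of a cover $C_0\to C_{k'}$. The restriction $t'$ of $t$ to $G_{K'}$ is a section of $(C_0)_{K'}$, and
$$\deg t'\cdot\deg(C_0\to C_{k'})=\deg(B'\to B_{k'})\cdot\deg t\neq0 .$$
By the first paragraph, exactly one point $w'\in C'(K')$ induces the same section of $\pi_1^{(\ell)}(C'_{K'})$ as $t'$ does. Since $t'$ extends to $G_K$, uniqueness shows that $w'$ is Galois invariant. So $w'\in C'(K)$. Its image in $C(K')$ is $w$, by the same uniqueness for $C_{K'}$. Now apply \eqref{nbhd}.
\end{proof}

\subsection{Twelve functions}\label{twelve}
For distinct $c,c'\in\PP^1(k)$, put
$$\langle A,A';c,c'\rangle=\frac{(A-c)(A'-c')}{(A-c')(A'-c)},$$
omitting the factors which involve $\infty$. As a function of $A$, this is the M\"obius transformation taking $c,c',A'$ to $0,\infty,1$.

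Assume that $k$ contains $i=\sqrt{-1}$. Let $\mu\in K-k$, let $Y$ be a proper curve over $K$, and let $u\in K(Y)-K$. Put $\lambda=\mu^4$ and $z=u^4$, and define
\begin{gather*}
g_0=z,\qquad g_1=\langle z,\lambda;0,\infty\rangle,\qquad g_2=\langle z,\lambda;0,1\rangle,\qquad g_3=\langle z,\lambda;1,\infty\rangle,\\
g_{\zeta,\eta}=\langle u,\eta\mu;\zeta,-\zeta\rangle\qquad\text{for }\zeta\in\{1,i\}\text{ and }\eta^4=1 .
\end{gather*}
We write $g_j$ for any one of these twelve functions. For a morphism $g$ from a surface $\cS$ to $\PP^1$, let $[g]$ be the class of $g^*\cO(1)$ in $\Pic\cS$.

\stmt{Lemma}\label{relation}{\em On every sufficiently blown up smooth projective model $\cS\to B$ of $Y$, the $g_j$ are morphisms and
\begin{equation}\label{pic}
2\sum_{\zeta,\eta}[g_{\zeta,\eta}]-3[g_0]+[g_1]-[g_2]-[g_3]=3[\lambda].
\end{equation}}

\begin{proof}
On $\PP^1\times\PP^1$ with coordinates $(A,A')$, the numerator and denominator of $\langle A,A';c,c'\rangle$ span a pencil of bidegree $(1,1)$. Its base scheme consists of the two reduced points $(c,c)$ and $(c',c')$.

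Blow up until $(u,\mu):\cS\to\PP^1\times\PP^1$ is a morphism and the following schemes are Cartier divisors. The first are the preimages $e_c$ of $(c,c)$ under $(z,\lambda)$, for $c=0,1,\infty$. The others are the preimages $e_{\alpha,\beta}$ of $(\alpha,\beta)$ under $(u,\mu)$, for $\alpha^4=\beta^4=1$. Put $h=[z]+[\lambda]$. Then
$$[g_1]=h-e_0-e_\infty,\qquad [g_2]=h-e_0-e_1,\qquad [g_3]=h-e_1-e_\infty ,$$
and therefore
\begin{equation}\label{down}
[g_2]+[g_3]-[g_1]=h-2e_1 .
\end{equation}
In the same way,
$$[g_{\zeta,\eta}]=[u]+[\mu]-e_{\zeta,\zeta/\eta}-e_{-\zeta,-\zeta/\eta}.$$
As $(\zeta,\eta)$ varies, each of the sixteen divisors $e_{\alpha,\beta}$ occurs once. Their sum is $e_1$, because $(u,\mu)\mapsto(u^4,\mu^4)$ is \'etale above $(1,1)$. Also $4([u]+[\mu])=h$. Hence
\begin{equation}\label{up}
\sum_{\zeta,\eta}[g_{\zeta,\eta}]=2h-e_1 .
\end{equation}
Twice \eqref{up} minus \eqref{down} equals $3h=3[g_0]+3[\lambda]$, which is \eqref{pic}.
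\end{proof}

From now on $C$ is the Fermat quartic, the smooth projective curve with affine equation $x^4+y^4=1$. The function $x^4:C\to\PP^1$ has degree $16$. It has ramification index $4$ above $0$, $1$ and $\infty$, and it is \'etale elsewhere.

\stmt{Theorem}\label{degree_thm}{\em In the situation of \ref{twelve}, suppose that there are morphisms $f_j:Y\to C_K$ with $g_j=x^4\circ f_j$. Let $s$ be a $\pi_1$-section of $Y$, and put $d_j=\deg(f_{j*}s)$. Then
$$16\Big(2\sum_{\zeta,\eta}d_{\zeta,\eta}-3d_0+d_1-d_2-d_3\Big)=3\deg(\lambda:B\to\PP^1).$$
In particular, one of the sections $f_{j*}s$ comes from a non-constant point of $C(K)$.}

\begin{proof}
Choose $\cS$ as in Lemma \ref{relation} so that every $f_j$ extends to a morphism $\cS\to C$. Take first Chern classes of \eqref{pic} in $H^2(\cS_{\kbar},\Z/\ell^n(1))$. The term $[g_j]$ is the pullback by $f_j$ of a class of degree $16$ on $C$. The term $[\lambda]$ is the pullback of a class of degree $\deg\lambda$ on $B$.

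Since $B$ and $C$ are $K(\pi,1)$'s, each term is the image of the corresponding pullback in group cohomology under
$$H^2(\pi_1(\cS_{\kbar}),\Z/\ell^n(1))\to H^2(\cS_{\kbar},\Z/\ell^n(1)).$$
This map is injective, by the Hochschild--Serre spectral sequence of the universal cover, whose $H^1$ vanishes. So \eqref{pic} already holds in the cohomology of $\pi_1(\cS_{\kbar})$.

By Proposition \ref{unramified}, $s$ induces a section $\sigma:\Delta_B\to\pi_1(\cS_{\kbar})$ of the projection to $\Delta_B$. Pulling back by $\sigma$ turns $[g_j]$ into $16d_j$ and $[\lambda]$ into $\deg\lambda$. This proves the formula modulo $\ell^n$ for all $n$. As $\lambda$ is non-constant, some $d_j$ is non-zero, and Proposition \ref{nonzero} applies.
\end{proof}

\section{Sections above a rational point}\label{sec_lift}

In this section we pass from $f_{j*}s$ back to $s$. The result is the following.

\stmt{Theorem}\label{lifting_thm}{\em Let $K$ be finitely generated over $\Q$, let $X$ be a curve over $K$, and let $f:X\to C_K$ be a non-constant morphism. Let $w=(x,y)\in C(K)$ be an affine point with $xy\neq0$. Every $\pi_1$-section $s$ of $X$ with $f_*s=s_w$ comes from a point of $\Xbar(K)$ above $w$.}

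\subsection{Results used}\label{used}
We need three published theorems.
\begin{enumerate}
\item\label{PS} (Pop and Stix \cite[Main Result]{PS}.) {\em Let $Y$ be a proper curve of genus at least $2$ over $\Q_p$. The image of a $\pi_1$-section of $Y$ lies in the decomposition group of a valuation on the function field of the universal cover which extends the $p$-adic valuation.} By restriction, $\Qbar_p(Y)$ then has a $G_{\Q_p}$-invariant valuation extending the $p$-adic one.
\item\label{Ch} (Chebotarev's theorem for schemes \cite[Chapter 9]{Serre}.) {\em Let $R$ be a domain which is smooth and of finite type over $\Z$. In the group of a connected finite \'etale Galois cover of $\Spec R$, every conjugacy class is the Frobenius class of a closed point whose residue field is a prime field.}
\item\label{Bo} (Bogomolov \cite{Bog}.) {\em For a non-zero abelian variety $J$ over a number field, the image of the Galois group in $\operatorname{Aut}(T_\ell J)$ contains an open subgroup of the scalars $\Z_\ell^\times$.} The same follows over finitely generated fields by specialization.
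\end{enumerate}

Let $\cC$ be the Fermat quartic over $\Z[1/2]$, which is smooth. A valuation extending the $p$-adic one has a center on the geometric special fiber of any proper model. This center is a point, not necessarily closed, and it is Galois invariant if the valuation is.

\stmt{Lemma}\label{cover}{\em Let $p$ be odd, and let $w\in\cC(\Z_p)$ be an affine point whose coordinates are units, with reduction $\overline w$. There are a finite extension $F/\Q_p$ and a connected finite \'etale cover $C'\to C_F$ with the following properties.
\begin{enumerate}
\item[(a)] $C'$ has an $F$-point above $w$.
\item[(b)] Every $G_F$-invariant valuation of $\Qbar_p(C')$ extending the $p$-adic valuation has center $\overline w$ on $\cC$.
\end{enumerate}}

\begin{proof}
{\em Step 1: a map to an elliptic curve.} Let $E$ be the elliptic curve $\beta^2=1-\alpha^4$ with origin $O=(0,1)$, and let $\omega=d\alpha/\beta$. It has a smooth model $\cE$ over $\Z_p$. The maps
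$$h_1(x,y)=(x,y^2),\qquad h_2(x,y)=(y,x^2)$$
extend to morphisms $\cC_{\Z_p}\to\cE$. Choose an integer $n$ congruent to $(x/y)(w)$ modulo $p$. Using the group law, define $h=nh_1+h_2-(nh_1+h_2)(w)$. From $x^3dx+y^3dy=0$ we get
$$h^*\omega=\Big(n-\frac xy\Big)\frac{dx}{y^2},\qquad d\Big(\frac xy\Big)=\frac{dx}{y^5}.$$
So $h^*\omega$ has a simple zero at $\overline w$ modulo $p$. Use the local coordinate $t=x-x(w)$ at $w$ and a parameter $\tau$ of the formal group of $\cE$. Then $h$ is given by a power series
$$H(t)=c_1t+c_2t^2+\cdots\in\Z_p[[t]],\qquad p\mid c_1,\quad c_2\in\Z_p^\times .$$
Multiplication by $p$ is given by $[p](\tau)=p\tau+\sum_{r\geq2}a_r\tau^r$. For one $d\in\{p,p^2\}$, the coefficient $a_d$ is a unit and $p\mid a_r$ for all $r<d$.

{\em Step 2: a component of positive genus.} Let $F=\Q_p(\varpi,\rho)$, where $\varpi^{d-1}=p$ and $\rho^2=p\varpi$. Let $\cO$ be its ring of integers and $\kappa$ its residue field. The valuation of $\rho$ is positive and less than that of $p$. Put
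$$C_1=\{(P,Q)\in C_F\times E_F: pQ=h(P)\}.$$
This is a finite \'etale cover of $C_F$, possibly disconnected, and it contains $(w,O)$.

Blow up $\cC_\cO$ along the ideal $(t,\rho)$ at $\overline w$, and blow up $\cE_\cO$ along the ideal $(\tau,\varpi)$ at the reduction of $O$. The two special fibers contain open affine lines, with coordinates $\xi=t/\rho$ and $\theta=\tau/\varpi$. Let $\cC_1$ be the closure of $C_1$ in the product of the two blow-ups. Along the product of the two affine lines, the formal completion of $\cC_1$ is cut out by
$$\frac{[p](\varpi\theta)-H(\rho\xi)}{p\varpi}.$$
This series has integral coefficients and reduces to $\theta+a_d\theta^d-c_2\xi^2$. So the special fiber of $\cC_1$ contains the curve
$$D^\circ:\quad c_2\xi^2=\theta+a_d\theta^d$$
as an open subscheme. All of $D^\circ$ maps to $\overline w$, and $(w,O)$ reduces to the point $P_0=(0,0)$.

The polynomial $\theta+a_d\theta^d$ is separable of odd degree $d\geq3$. Hence $D^\circ$ is smooth, its smooth completion $D$ has positive genus, and $D-D^\circ$ is a single rational point $P_\infty$.

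{\em Step 3: a cover with no invariant points outside $D^\circ$.} Let $J_D$ be the Jacobian of $D$, and let $M=J_D(\kappa)$. Pull back the Lang isogeny of $J_D$ along $P\mapsto[P-P_\infty]$. This gives an $M$-torsor on $D$ which is trivial at $P_\infty$. On its fiber at $P_0$, Frobenius acts as translation by $m=[P_0-P_\infty]\neq0$.

A trivialization at $P_\infty$ defines a class in $H^1_c(D^\circ,M)$. Extend it by zero to the proper curve $\cC_1\otimes\kappa$, and subtract the class pulled back from $\Spec\kappa$ whose Frobenius is $m$. We obtain an $M$-torsor on $\cC_1\otimes\kappa$ which is trivial at $P_0$. On the complement $W$ of $D^\circ$ it is constant, with Frobenius $-m$. By proper base change it extends to an $M$-torsor $\cC'\to\cC_1$.

By Hensel's lemma, $(w,O)$ lifts to an $F$-point of $\cC'$. Let $C'$ be the component of the generic fiber through this point, so that (a) holds. Over $W$, the geometric special fiber of $\cC'$ is $W_{\overline\kappa}\times M$, and Frobenius translates the second factor by $-m$. It therefore has no Galois invariant point. So the center of an invariant valuation lies over $D^\circ$, and hence over $\overline w$. This proves (b).
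\end{proof}

\stmt{Lemma}\label{fixed}{\em Let $K$ and $w$ be as in Theorem \ref{lifting_thm}. Let $f:Y\to C_K$ be a non-constant morphism from a proper curve, and let $s$ be a $\pi_1$-section of $Y$ with $f_*s=s_w$. Then each element of $G_K$ fixes a point of the finite set $Z=f^{-1}(w)(\Kbar)$.}

\begin{proof}
Choose a smooth finitely generated $\Z[1/2]$-algebra $R$ with fraction field $K$, such that:
\begin{itemize}
\item the coordinates of $w$ are units of $R$;
\item $f$ extends to a morphism $\mathcal Y\to\cC_R$ from a proper $R$-scheme;
\item the reduced preimage $\mathcal Z$ of $w$ is finite \'etale over $R$.
\end{itemize}
By \ref{used}\eqref{Ch}, it suffices to show that every homomorphism $R\to\F_p$ lifts to an $\F_p$-point of $\mathcal Z$.

Lift \'etale coordinates at the given point to algebraically independent elements of $\Z_p$. Hensel's lemma then lifts $R\to\F_p$ to an injection $R\to\Z_p$. Base change along the resulting embedding $K\to\Q_p$, keeping the names $Y$, $s$ and $w$.

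Take $F$ and $C'$ from Lemma \ref{cover}. By (a), we may regard $\pi_1(C')$ as an open subgroup of $\pi_1(C_F)$ containing $f_*s(G_F)$. Choose an open characteristic subgroup $N$ of $\Delta_Y$ with $f_*N\subset\Delta_{C'}$. Let $Y'$ be the neighborhood of $s$ defined by $Ns(G_{\Q_p})$. Then $Y'_F\to C_F$ lifts to $C'$.

The curve $Y'$ has a $\pi_1$-section and has genus at least $3$. By \ref{used}\eqref{PS}, there is a $G_{\Q_p}$-invariant valuation $\nu$ on $\Qbar_p(Y')$ extending the $p$-adic one. Property (b), applied to its restriction to $\Qbar_p(C')$, shows that the center of $\nu$ on $\cC$ is $\overline w$. The center of $\nu$ on $\mathcal Y$ is then a Galois invariant point of $\mathcal Z(\overline\F_p)$, as required.
\end{proof}

\stmt{Lemma}\label{cocycles}{\em Let $J$ be an abelian variety over a finitely generated field $K$, and let $T=T_\ell J$. Let $c_1,\ldots,c_r$ be cocycles representing non-zero classes in $H^1(K,T)$. Then there is $g\in G_K$ with $c_j(g)\notin(g-1)T$ for all $j$.}

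\begin{proof}
Let $G'$ be the kernel of the action of $G_K$ on $T$. Each $c_j$ restricts to a homomorphism on $G'$. If this homomorphism is non-zero, the index in $G'$ of the subgroup $\{g\in G':c_j(g)\in\ell^nT\}$ tends to infinity with $n$. By \ref{used}\eqref{Bo}, we can choose $\gamma\in G_K$ acting as a scalar $a$ with $(a-1)T=\ell^nT$, where $n$ is so large that all these indices exceed $r$.

For $g\in G'$ we have $c_j(g\gamma)=c_j(g)+c_j(\gamma)$ and $(g\gamma-1)T=\ell^nT$. If $c_j|_{G'}\neq0$, the elements $g\in G'$ with $c_j(g\gamma)\in\ell^nT$ form at most one coset of the above subgroup. These cosets cannot cover $G'$. Choose $g$ outside all of them.

If $c_j|_{G'}=0$, then $c_j$ factors through $G_K/G'$, in which $\gamma$ is central. Hence $(a-1)c_j(\sigma)=(\sigma-1)c_j(\gamma)$ for all $\sigma$. If $c_j(\gamma)$ were in $(a-1)T$, this would make $c_j$ a coboundary. So $c_j(g\gamma)=c_j(\gamma)\notin\ell^nT$ in this case too, and $g\gamma$ has the required property.
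\end{proof}

\begin{proof}[Proof of Theorem \ref{lifting_thm}]
The completion of each neighborhood of $s$ satisfies the hypotheses of Lemma \ref{fixed}. By \eqref{nbhd}, it suffices to show that the set $Z$ in that lemma contains a $K$-point. Let $J$ be the Jacobian of $Y$. Choose a finite Galois extension $K'/K$ over which all points of $Z$ are rational. For $q\in Z$, let $c_q\in H^1(K',TJ)$ be the difference between $s$ and $s_q$, and fix a cocycle representing it.

We first claim that
\begin{equation}\label{claim}
\text{for each $g\in G_{K'}$ there is $q\in Z$ with $c_q(g)\in(g-1)TJ$.}
\end{equation}
Let $Y_n$ be the neighborhood of $s$ whose geometric fundamental group is the kernel of $\Delta_Y\to TJ/n$. Its fiber above $q$ is the $TJ/n$-torsor with class $\pm c_q$. By Lemma \ref{fixed} for $Y_n$, the element $g$ fixes a point in one of these fibers. Thus $c_q(g)\in(g-1)TJ+nTJ$ for some $q$. Since $Z$ is finite, one $q$ works for infinitely many factorials $n$. Since $(g-1)TJ$ is closed, \eqref{claim} follows.

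Next we show that some $c_q$ is zero. If not, choose for each $q$ a prime at which $c_q$ has a non-zero component, and let $L$ be the finite set of these primes. For $\ell\in L$, let $\mathcal G_\ell$ be the image of $G_{K'}$ in $(T_\ell J)^Z\rtimes\operatorname{Aut}(T_\ell J)$ under $g\mapsto((c_q(g))_q,g)$. Replace $K'$ by a finite extension so that every $\mathcal G_\ell$ is pro-$\ell$. Non-zero classes remain non-zero, because $T_\ell J$ has no non-zero invariants under any open subgroup. The map $G_{K'}\to\prod_{\ell\in L}\mathcal G_\ell$ is surjective, since the factors have coprime orders. Apply Lemma \ref{cocycles} at each $\ell\in L$ to the non-zero $\ell$-components of the $c_q$, and choose $g\in G_{K'}$ with the resulting image in each $\mathcal G_\ell$. This $g$ contradicts \eqref{claim}.

So $c_q=0$ for some $q$. By the last paragraph of \ref{notation}, this $q$ is unique. As $s$ is defined over $K$, we have $\sigma c_q=c_{\sigma q}$ for $\sigma\in G_K$. Hence $q$ is $G_K$-invariant.
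\end{proof}

\section{Applications}

We now combine Theorems \ref{degree_thm} and \ref{lifting_thm} to prove the results of the introduction. Throughout, $K$ is finitely generated over $\Q$.

We use Abhyankar's lemma in the following form. Let $z:Y\to P$ be a non-constant morphism of curves over $\Kbar$, and let $P'\to P$ be a finite cover. Suppose that $z$ is $e$-divisible at $a$ whenever a point of $P'$ above $a$ has ramification index $e$. Then $z$ lifts to $P'$ on a connected finite \'etale cover of $Y$. Note also that $m$-divisibility is preserved by precomposition with any non-constant morphism.

\stmt{Theorem}\label{criterion}{\em Let $X$ be a hyperbolic curve over $K$. Suppose that a connected finite \'etale cover $Y$ of $X_{\Kbar}$ has a non-constant morphism $z:Y\to\PP^1$ which is $4$-divisible at $0,1,\infty,\lambda$, with $\lambda$ transcendental over $\Q$. Then every $\pi_1$-section of $X$ comes from exactly one point of $\Xbar(K)$.}

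\begin{proof}
Choose $\mu$ with $\mu^4=\lambda$. Since $z$ is $4$-divisible at $0$ and $\infty$, we may replace $Y$ by a finite \'etale cover on which $z=u^4$. The fourth power map is \'etale above $1$ and $\lambda$. So $u$ is $4$-divisible at $\eta$ and at $\eta\mu$ whenever $\eta^4=1$. It follows that each of the twelve functions $g_j$ of \ref{twelve} is $4$-divisible at $0$, $1$ and $\infty$. After a further finite \'etale cover, there are morphisms $f_j:Y\to C$ with $g_j=x^4\circ f_j$. They extend to $\overline Y$.

Let $s$ be a $\pi_1$-section of $X$. By Lemma \ref{descent}, uniqueness holds, and we may replace $K$ by any finite extension. So we may assume that $i,\mu\in K$, that $Y$, $u$ and the $f_j$ are defined over $K$, and that $s(G_K)\subset\pi_1(Y)$. We may also assume that $K$ contains a square root of $\lambda^3-1$.

Extend $\lambda$ to a transcendence basis $\lambda,t_2,\ldots,t_r$ of $K$ over $\Q$. Let $k$ be the algebraic closure of $\Q(t_2,\ldots,t_r)$ in $K$. Then $K=k(B)$ for a proper curve $B$ on which $\mu$ is non-constant. This curve has positive genus, as it dominates an elliptic curve.

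Apply Theorem \ref{degree_thm} to the section of $\overline Y$ induced by $s$. For some $j$ we get $f_{j*}s=s_w$ with $w$ non-constant. The points of $C$ at infinity or with $xy=0$ are constant, so Theorem \ref{lifting_thm} applies to $f_j:Y\to C_K$. It shows that $s$, as a section of $Y$, comes from a point of $\overline Y(K)$. As a section of $X$, it comes from the image of that point.
\end{proof}

\stmt{Lemma}\label{five}{\em The hypothesis of Theorem \ref{criterion} holds if a connected finite \'etale cover $Y$ of $X_{\Kbar}$ has either of the following.
\begin{enumerate}
\item[(a)] A non-constant morphism $h$ to a proper curve $E$ of genus $1$ with transcendental $j$-invariant, which is $2$-divisible at some point.
\item[(b)] A non-constant morphism to $\PP^1$ which is $2$-divisible at five distinct points, some four of which have transcendental cross ratio.
\end{enumerate}}

\begin{proof}
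In case (a), take the given point as the origin and write $E$ as $v^2=z(z-1)(z-\lambda)$. Then $\lambda$ is transcendental. Pulling back multiplication by $2$ along $h$ gives a finite \'etale cover of $Y$. On a component of it there is a map $h'$ to $E$ with $2h'=h$. This map is $2$-divisible at each point of $E[2]$. So $z\circ h'$ is $4$-divisible at $0,1,\infty,\lambda$.

In case (b), let $E\to\PP^1$ be the double cover branched at the four points. Its $j$-invariant is transcendental. The given morphism lifts to $E$ on a finite \'etale cover of $Y$. The lift is $2$-divisible at a point of $E$ above the fifth point, so (a) applies.
\end{proof}

\stmt{Corollary}\label{cor_curves}{\em Let $X$ be a hyperbolic curve over $K$ such that $X_{\Kbar}$ cannot be defined over $\Qbar$. Suppose that $X$ is proper and geometrically hyperelliptic or bielliptic, or that $X$ is affine of genus $0$ or $1$. Then the section conjecture holds for $X$, and for every curve over $K$ with a non-constant morphism to $X$.}

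\begin{proof}
The hypothesis of Theorem \ref{criterion} passes to any curve dominating $X$, by pulling back the cover. So it is enough to verify it for $X$, and we work over $\Kbar$.

Suppose that $X$ has genus $0$. Some four of its punctures have transcendental cross ratio, since otherwise $X$ would be defined over $\Qbar$. The inclusion $X\subset\PP^1$ is vacuously $4$-divisible at these points.

Suppose that $X$ is hyperelliptic. The double cover $X\to\PP^1$ has at least six branch points. For the same reason, some four of them have transcendental cross ratio. So Lemma \ref{five}(b) applies.

In the two remaining cases, there is a map $X\to E$ to a proper curve of genus $1$ which is $2$-divisible at each point of a non-empty finite set $S$. It is either a double cover with branch locus $S$, or the inclusion of $E-S$. The pair $(E,S)$ cannot be defined over $\Qbar$, since $X$ cannot. If $j(E)$ is transcendental, apply Lemma \ref{five}(a).

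Otherwise, identify $E$ with the base change of an elliptic curve $E_0$ over $\Qbar$. Then there are $P_1,P_2\in S$ with $P_1-P_2\notin E_0(\Qbar)$. After a translation we may assume that $P_2=-P_1$, and then $P_1\notin E_0(\Qbar)$. Compose $X\to E$ with the quotient map $E\to E/\{\pm1\}=\PP^1$. The composite is $2$-divisible at the four branch points of the quotient map, which are algebraic. It is also $2$-divisible at the image of $\pm P_1$, which is transcendental. So Lemma \ref{five}(b) applies.
\end{proof}

\note{Remark} If $K$ is transcendental over $\Q$, then every curve $X$ over $K$ has a dense open subset to which Theorem \ref{criterion} applies. Choose a non-constant function on $X$ and a transcendental $\lambda\in K$, and remove the fibers above $0$, $1$, $\infty$ and $\lambda$. The theorem then also applies to every smaller dense open subset.

\end{document}
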